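\documentclass[10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmC}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{obs}[prop]{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The list of phase portraits of degree $n$ is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider planar phase portraits with finitely many singular points and separatrices. We prove that no algorithm decides whether such a portrait is realized by a polynomial vector field of a given degree.
\end{abstract}
\maketitle

\section{Introduction}

Hilbert's sixteenth problem asks which topological pictures are possible in a given degree. For real algebraic curves, Tarski's theorem gives an algorithm which lists the pictures in every degree. For planar polynomial vector fields, Hilbert asked about the number and position of limit cycles. The full question, pursued for decades in degree two (see e.g.\ \cite{AKL}), is to list the phase portraits of degree $n$.

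A proof that the number of limit cycles is bounded in terms of $n$ has recently been announced \cite{O}. See \cite{Gu} for its consequences for smooth families, and \cite{LQS,Lu} for lower bounds. That result implies that the list of portraits of degree $n$ with isolated singular points is finite. We prove that this list cannot be computed from $n$. The obstruction does not come from the number of limit cycles, since our portraits have only one.

Our starting point is the Abel equation $\Psi(f(x))-\Psi(x)=1$ for a return map $f$, studied for Dulac germs by Marde\v si\'c, Resman, Rolin and \v Zupanovi\'c \cite{MRRZ}. Two points of a transversal lie on the same spiral exactly when their Fatou coordinates $\Psi$ differ by an integer. The phase portrait records that they lie on the same spiral, but does not record the integer. Realizability of a portrait thus contains an existential quantifier over $\Z$, and we use it to encode Hilbert's tenth problem.

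Arnold \cite{Ar} asked whether qualitative questions on polynomial vector fields can be algorithmically unsolvable. Negative results such as \cite{CD} rely on transcendental functions, or on more dimensions. In the plane there are positive results. The periodic orbits of a structurally stable field are computable \cite{GZ}. If the degree is not prescribed, all configurations of limit cycles \cite{LR} and large classes of portraits \cite{SS} are realizable. These results do not address realizability in a given degree.

The main difficulty is that a portrait is purely topological, while we need exact information on \emph{every} field of degree $n$ which realizes it. We construct portraits which force a field of the least possible degree to be Darboux integrable, with exactly one focus (Proposition~\ref{prop:darboux}). Local rigidity of integrable fields goes back to Ilyashenko \cite{Il} and Movasati \cite{Mo}. Our statement is global, as the field is not assumed to be close to an integrable one.

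Several ingredients are borrowed. The counting of tangencies is Khovanskii's form of Rolle's theorem \cite{Kh}. The encoding of real algebra by lines is due to von Staudt and is used as in Mn\"ev \cite{Mn}. Detecting integers up to a controlled error is an idea of Richardson \cite{Ri}. Connections with an invisible number of turns are the ``sparkling'' connections of \cite{MP,IKS}.

\smallskip
\paragraph{\bf Perspectives}
Our portraits are not structurally stable, and some of their singular points are degenerate. We do not know whether realizability is decidable for structurally stable portraits. Our method says nothing about the computability of the Hilbert numbers.

\smallskip
\paragraph{\bf Organization of the paper}
Section~\ref{sec:main} states the result. Section~\ref{sec:grids} proves the rigidity statement. Section~\ref{sec:gates} attaches geometric data to a Diophantine equation, and Section~\ref{sec:proof} proves the Theorem. Two auxiliary lemmas are proved in the Appendix.

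\section{Main definitions and results}\label{sec:main}

Two vector fields on $\R^2$ are \emph{equivalent} if a homeomorphism of $\R^2$ maps the oriented orbits of one to those of the other. We only consider fields with finitely many separatrices in the sense of Markus. In particular, they have finitely many singular points and limit cycles.

\begin{defi}[Finite portraits]
A \emph{skeleton} is a finite set of orbits containing all separatrices and at least one orbit of each component of their complement (each canonical region). It determines the field up to equivalence \cite{Ma,Ne,EJ}. A \emph{finite portrait} is a finite word describing a skeleton: its orbits, their limit sets, their mutual position in the plane, and the boundaries of the canonical regions. It is \emph{realizable in degree $n$} if it describes a skeleton of a real polynomial vector field of degree at most $n$.
\end{defi}

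The choice of coding does not matter. We use only that the words with a given number of orbits form a finite computable list, and that the above information can be read from a word.

\begin{thmC}
There is no algorithm which, given a finite portrait $\Pi$ and an integer $n$, decides whether $\Pi$ is realizable in degree $n$. This remains true for portraits with exactly one limit cycle.

More precisely, fix $\nu\ge1$. From $p\in\Z[\xi_1,\dots,\xi_\nu]$ one can compute finitely many pairs $(\Pi_k,n_k)$, each $\Pi_k$ having one limit cycle, such that the following are equivalent:

1. The equation $p=0$ has a solution in positive integers.

2. Some $\Pi_k$ is realizable in degree $n_k$.
\end{thmC}

The first paragraph follows from the second. Indeed, by the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, property 1 is undecidable for some fixed $\nu$.

\begin{obs}
It follows that the least degree in which a finite portrait is realizable is not a computable function of the portrait. Moreover, if ZFC is consistent, some true statement ``$\Pi$ is not realizable in degree $n$'' is unprovable in ZFC. Otherwise a search through proofs would enumerate the unsolvable equations.
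\end{obs}

\section{Rigidity of grids}\label{sec:grids}

Let $X=P\partial_x+Q\partial_y$ be a polynomial field with finitely many singular points, and put $\omega=P\,dy-Q\,dx$.

\begin{defi}[Grids]
A \emph{grid of type $(d_0,d,N)$} for $X$, where $N\geq1$, is a graph $G\subset\R^2$ formed by $d$ properly embedded topological lines $\Gamma_1,\dots,\Gamma_d$ (\emph{pseudo-lines}) and $2N$ disjoint Jordan curves (\emph{ovals}), such that:
\begin{itemize}
\item[(G1)] Two pseudo-lines meet at one point, and a pseudo-line meets an oval at two points. These points are the vertices. Each edge is an orbit. Each vertex is a singular point, divided by the edges into hyperbolic sectors, and each curve passes through it along opposite edges.
\item[(G2)] Each $\Gamma_i$ has two points $c_i^\pm$, not vertices, between which lie all its intersections with the other pseudo-lines. There are $N$ ovals surrounding $c_i^-$, and the other $N$ surround $c_i^+$.
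\item[(G3)] Each face, bounded or not, has a return map. That is, if a transversal arc issues from an edge into the face, the orbits through its points near the edge meet the arc again.
\item[(G4)] The \emph{free} pseudo-lines $\Gamma_1,\dots,\Gamma_{d_0}$ contain only vertices of valence $4$. Each bounded cell of their arrangement is a face of $G$, filled by closed orbits around a center.
\item[(G5)] $d_0\ge 10s_0^2$, where $s_0=d-d_0+4N+3$.
\end{itemize}
\end{defi}

Throughout this section $X$ has a grid and
\[
\deg X\le D+1,\qquad D:=d+4N.
\]

\subsection{The pseudo-lines are straight}

\begin{lem}\label{lem:rolle}
Let $\Delta$ be a line transversal to the edges. Each component of $\Delta\setminus G$ with an endpoint on an edge contains a zero of $\omega|_\Delta$. In particular, if $\Delta$ avoids the vertices, it meets $G$ in at most $D$ points.
\end{lem}

\begin{proof}
The component cuts its face into two parts. If $X$ were transversal to it, orbits could cross it in one direction only, and hence only once. This contradicts (G3). Finally, $\omega|_\Delta$ has degree at most $D+1$.
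\end{proof}

By Sard's theorem, almost every line is transversal to the edges. So is almost every line through a given vertex. A \emph{test line} for $\Gamma_i$ is a line passing close to both points $c_i^\pm$. By (G2), it meets each of the other $d-1$ pseudo-lines, and meets each oval at least twice.

\begin{lem}
Each $\Gamma_i$ is a straight line.
\end{lem}

\begin{proof}
Take small arcs of $\Gamma_i$ around $c_i^-$ and $c_i^+$. If they do not lie on a common line, the lines meeting both contain an open set of lines. A generic one meets $G$ in at least $2+(d-1)+4N=D+1$ points, contrary to Lemma~\ref{lem:rolle}. So both arcs lie on a line $L$, which is therefore invariant.

It remains to see that $L$ follows $\Gamma_i$ through each vertex $v$ that they reach together. Let $m$ curves of the grid pass through $v$. Two of the $2m$ edges at $v$ lie on $L$. Let $u$ of the others lie on a given side of $L$.

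Fix a small disc around $v$. Take a generic line very close to $L$, passing on that side of $v$ and crossing $L$ inside the disc. Inside the disc it meets $L$ and each of the $u$ edges. Being a test line, it meets $G$ at least $D-m$ times outside the disc. Thus $u\le m-1$. This holds for both sides, so the two edges on $L$ are opposite.
\end{proof}

We write $\Gamma_i=\{\ell_i=0\}$ with $\ell_i$ affine.

\subsection{The centers give an integrating factor}

\begin{lem}\label{lem:closed}
There are a set $I$ of at least $d_0-1$ free lines and a polynomial $A$ of degree at most $s:=D+2-|I|\le s_0$ such that, with $L=\prod_{i\in I}\ell_i$, the form $\theta=\omega/(AL)$ is closed. On each line of $I$, the polynomial $A$ is not identically zero, and it vanishes at all vertices which do not lie on another line of $I$.
\end{lem}

\begin{proof}
Call the intersection $v_{ik}$ of two free lines a \emph{node}. A generic line through $v_{ik}$, close to $\Gamma_i$, meets $G$ in at least $D-2$ other points, which lie on both sides of $v_{ik}$. By Lemma~\ref{lem:rolle}, $\omega$ has at least $D$ zeros on it outside $G$. Its zero at $v_{ik}$ is thus simple, so the linear part of $X$ at $v_{ik}$ is not zero.

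The polynomial $X|_{\Gamma_i}$ changes sign at each of the $D-1$ vertices of $\Gamma_i$. Hence these zeros are simple, except that one of them may be triple. Put $h_{ik}=1$ if $X|_{\Gamma_i}$ has a triple zero at $v_{ik}$, and $h_{ik}=0$ otherwise. We have just seen that $h_{ik}$ and $h_{ki}$ are not both $1$.

Choose a transversal across each bounded edge of the free arrangement. Let $\rho$ be the distance to the edge and $\sigma=-\log\rho$. By (G4), the corner maps around each bounded cell compose to the identity. We use this twice, together with the following elementary fact about the plane graph formed by these edges.

\smallskip
$(*)$ \emph{Attach elements $m(v,e)$ of an abelian group to the pairs of a node $v$ and an adjacent edge $e$. Suppose that the differences $m(v,e')-m(v,e)$ at the corners of each bounded cell sum to zero. Then, after adding a function of $v$, the element $m(v,e)$ depends only on $e$.}

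\smallskip
Indeed, the cochain $e=[v,v']\mapsto m(v,e)-m(v',e)$ vanishes on the boundaries of the cells, so it is a coboundary.

Say that a germ $f$ at $+\infty$ has \emph{level} $j$ if $\log_k f(\sigma)\sim\log_{k-j}\sigma$ for all large $k$, where $\log_k$ is the iterated logarithm. Levels add under composition. By Lemma~\ref{lem:corner}, the corner map from $\Gamma_k$ to $\Gamma_i$ has level $h_{ik}-h_{ki}$. So $(*)$ gives integers $e_i$ with $h_{ik}-h_{ki}=e_i-e_k$. Let $I$ be the set where $e_i$ is maximal. Each line has at most one triple zero, so at most one free line is outside $I$. Nodes of two lines of $I$ are hyperbolic. At the other nodes the triple zero is along the line of $I$.

Along $\Gamma_i$, $i\in I$, invariance gives
\[
\omega=a_i\,(L/\ell_i)\,d\ell_i ,
\]
where $a_i$ is a non-zero polynomial on $\Gamma_i$ of degree at most $s$. The node $v_{ik}$, $i,k\in I$, is a saddle, so $a_i$ and $a_k$ have the same sign there.

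On the edges of the exceptional line, if there is one, replace $\sigma$ by $\rho^{-2}$. By Lemma~\ref{lem:corner}, every corner map now has the form
\[
\sigma_{e'}\sim \frac{m(v,e')}{m(v,e)}\,\sigma_e .
\]
Here $m(v,e)>0$ is the same for the two edges of a line of $I$ at $v$. At a hyperbolic node it equals $1/|a_i(v)|$ for $e\subset\Gamma_i$. By $(*)$ there are $\lambda_i>0$ with
\[
a_i(v_{ik})/\lambda_i=a_k(v_{ik})/\lambda_k,\qquad i,k\in I.
\]

The polynomials $a_i/\lambda_i$ thus define a section of $\mathcal O(s)$ on the projective nodal curve $L=0$. Since $H^1(\mathbb P^2,\mathcal O(j))=0$ for all $j$, this section is the restriction of a polynomial $A$ of degree at most $s$. This $A$ has the stated zeros, and
\[
\frac{\omega}{L}=A\sum_{i\in I}\lambda_i\frac{d\ell_i}{\ell_i}+\beta
\]
with a polynomial form $\beta$ of degree at most $s-1$. Consequently
\[
A^2\,d\theta=A\,d(\omega/L)-dA\wedge(\omega/L)=A\,d\beta-dA\wedge\beta
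\]
is a polynomial $2$-form of degree less than $2s$.

At a center, both $\omega$ and $d\omega$ vanish. So this $2$-form has a zero in each of the $(d_0-1)(d_0-2)/2$ bounded cells. On the other hand, a real curve of degree at most $2s$ has at most $8s^2$ connected components \cite{Mi}. After discarding factors $\ell_i$, at most $4sd_0$ of its half-branches end on the free lines. It therefore meets at most $4sd_0+8s^2$ cells. By (G5) this is too few, so $d\theta=0$.
\end{proof}

\subsection{A limit cycle gives the focus}

\begin{prop}\label{prop:darboux}
Suppose that $X$ also has a limit cycle $\gamma$, with orbits spiralling to it from inside. Then, up to sign,
\begin{equation}\label{eq:theta}
\theta=\sum_{i=1}^d\lambda_i\frac{d\ell_i}{\ell_i}+\sum_k w_k\frac{dF_k}{F_k}+\re\Big(\alpha\frac{dz}{z}\Big),\qquad \lambda_i>0 .
\end{equation}
Here $z$ is a complex affine function with a single real zero $p_0$, which lies inside $\gamma$. The $F_k$ are the irreducible factors of a squarefree real polynomial $\widetilde F$ of degree $4N$, which vanishes at every vertex lying on an oval. The residue $\lambda_\infty$ of $\theta$ along the line at infinity is positive. If $\widetilde F$ is irreducible, its residue is positive.
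\end{prop}

\begin{proof}
A line of $G$ outside $I$ contains $|I|>s$ zeros of $A$, so its equation divides $A$. Let $A'$ be the quotient of $A$ by all these lines. It has degree at most $4N+2$. On each line of $I$ it vanishes at the $4N$ vertices lying on ovals.

Take a closed transversal $\tau$ just inside $\gamma$. The curve $AL=0$ is invariant and contains no spiral, so $\tau$ avoids it, and $\int_\tau\theta\ne0$. A closed rational form is the sum of an exact rational form and of constant multiples of the forms $df/f$, where $f$ runs over the complex irreducible factors of the denominator \cite{CM}. Real factors do not contribute to $\int_\tau\theta$. So $A'$ has a non-real factor $z$ with non-zero winding number along $\tau$, and $z$ has a real zero $p_0$ inside $\tau$.

The factor $z$ has at most $s^2$ real zeros, so some line $\Gamma$ of $I$ avoids them. The polynomial $\widetilde F=A'/(z\bar z)$ has $4N$ distinct zeros on $\Gamma$ and does not vanish identically there. Hence $\deg z=1$, $\deg\widetilde F=4N$, and these are all the zeros of $\widetilde F$ on $\Gamma$, each of them simple. Thus $AL=\ell_1\cdots\ell_d\,\widetilde Fz\bar z$ is squarefree of degree $D+2$. All poles of $\theta$, including the line at infinity, are simple, and \eqref{eq:theta} follows.

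Every other line of $G$, and every branch of $\widetilde F=0$ meeting $\Gamma$, crosses $\Gamma$ at a saddle. So their residues have the sign of the residue of $\Gamma$, which we take to be positive.

Suppose that $\widetilde F(v)\neq0$ at a vertex $v$ lying on an oval and on $j$ lines. Near $v$ there is then a first integral equal to a unit times a product of $j$ factors $|\ell_i|^{\lambda_i}$. At most $2j$ half-orbits tend to $v$, whereas $v$ has valence $2j+2$. Hence $\widetilde F(v)=0$.

Finally, restrict $\theta$ to a generic line close to $\Gamma$, with parameter $t$. It has $D$ real poles, at the points of $G$, with positive residues. By Lemma~\ref{lem:rolle} its numerator has degree $D+1$, with one simple zero in each complementary interval. So $\theta\sim-\lambda_\infty\,dt/t$ with $\lambda_\infty>0$.
\end{proof}

\section{Gates and Diophantine equations}\label{sec:gates}

Let $(r,\vartheta)$ be polar coordinates centered at $o=(0,2)$. Our model is
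\[
H_\delta=\sqrt2\log|y|-\log r^2+\delta\vartheta,\qquad B_0=yr^2,\qquad\omega_\delta=B_0\,dH_\delta .
\]
The form $\omega_\delta$ is polynomial of degree $2$.

\begin{example}
For small $\delta>0$ the leaves of $\omega_\delta$ spiral around $o$. Near $(\frac12,2)$, the return map on the line $y=2$ is $x\mapsto e^{\pi\delta}x$, with Fatou coordinate $\Psi=\log x/(\pi\delta)$. The points $x=\frac12$ and $x=\frac12-\delta t$ lie on the same leaf when their values of $\Psi$ differ by an integer $k$, and then $t\to\pi k/2$ as $\delta\to0$.

Below, \emph{inner gates} force a spiral to pass near such points. \emph{Outer gates} force an unknown field to be close to the model.
\end{example}

Fix $\nu$ and $p$, and put
\[
J=3(\nu+74),\qquad M=J+2,\qquad N=JM+1.
\]
Let $b_1,\dots,b_{36}$ be the points of $\{1,\dots,6\}\times\{-6,\dots,-1\}$. A polynomial of degree at most $5$ is determined by its values at these points. Let $\delta_0>0$ be a rational number, small enough for the estimates of Subsection~\ref{sec:est}. It depends only on $\nu$.

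\begin{defi}[Data]
A \emph{datum} consists of numbers $\delta,R,t_0,\dots,t_{\nu+1}$, points $b'_1,\dots,b'_{36}$, points $q_1,\dots,q_J$ called \emph{markers}, and a real polynomial $F$. Its \emph{outer gates} are the closed discs of radius $R$ around the $b_i$ and the $b_i'$. Its \emph{inner gates} are those around $g_j=(\frac12-\delta t_j,2)$. Three markers are assigned to each of these $\nu+74$ gates, in a fixed way. We require:
\begin{itemize}
\item[(D1)] $0<\delta\le\delta_0$, $\ 0<R\le\delta^6$, $\ 0=t_0<\dots<t_{\nu+1}\le\delta^{-1/8}$ and $\frac32\le t_1\le\frac53$. The numbers $\xi_j=(t_{j+1}-t_j)/t_1$, $1\le j\le\nu$, are at least $\frac12$, and $|p|<1$ on the cube with center $\xi$ and half-side $\delta^{1/2}$.
\item[(D2)] $|b_i'-b_i|=\delta^4$ and $|\omega_\delta(b_i)(b_i'-b_i)|\le\delta^6$.
\item[(D3)] $F$ has degree $4N$ and is irreducible over $\mathbb C$. Its zeros in $\RP$ lie in $\{x^2+y^2<100,\ y\ne\frac12\}$. Every real line containing $4N$ distinct real zeros of $F$ has an equation $y=u+vx$ with $|u|,|v|\le\delta^2$.
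\item[(D4)] Each $q_j$ lies in the interior of its gate and is an ordinary $(j+2)$-fold point of $F=0$ with real branches. On the boundary of each gate, $R^{6M+1}\le|F|\le1$. On the convex hull of its three markers, $|F|\le R^{6M+2}$.
\end{itemize}
\end{defi}

The gates are pairwise disjoint. Put $K=16N^2+1$. Let $S$ be the set of $K$-tuples of distinct points of $\RP$ which some projective transformation maps into the curve $F=0$ of some datum. By the Tarski--Seidenberg theorem, $S$ is semialgebraic over $\mathbb Q$, with a description computable from $p$.

A \emph{plan} is a finite list of abstract points and lines, with prescribed incidences, non-incidences and distinctness conditions. It may be realized in $\RP$, or by vertices and pseudo-lines of a grid. Coincidences which are not forbidden are allowed.

\begin{lem}\label{lem:plan}
One can compute a plan with distinguished points $P_1,\dots,P_K$, called pins, such that:
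\begin{itemize}
\item[(a)] In every realization in $\RP$, the pins form an element of $S$.
\item[(b)] Let $(P_k)\in S$. Let $U\ne V$ be points such that the line $UV$ contains no $P_k$, and $UP_1\ne UP_2$. Let $\Delta_0$ be a line avoiding $U$ and $V$, let $P_k'=VP_k\cap\Delta_0$, and let $\Delta_1$ be a line through $U$. Then there is a realization with pins $P_k$, in which each point lies on two distinct lines. Its lines are $UV$, $\Delta_0$, $UP_k$, $VP_k$, $UP_k'$ and some additional lines. The additional lines can be taken arbitrarily close to $\Delta_1$, meeting each other and the listed lines through $U$ arbitrarily close to $U$.
\end{itemize}
\end{lem}

The proof is in the Appendix.

\section{Proof of the Theorem}\label{sec:proof}

Let $d_1$ be the number of lines of the plan, and put $d_0=10(d_1+4N+3)^2$.

\begin{defi}
A polynomial field $X$ with finitely many singular points is \emph{admissible} if:
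\begin{itemize}
\item[(A1)] It has a grid $G$ of type $(d_0,d,N)$ for some $d\le d_0+d_1$. The non-free pseudo-lines are the lines of a realization of the plan in $G$, whose pins lie on ovals. No orbit outside $G$ tends to infinity in either direction.
\item[(A2)] For each $j=1,\dots,J$, exactly one singular point outside $G$ has $2(j+2)$ sectors, all hyperbolic. We call it the $j$-th marker of $X$. These markers are grouped in triples, and named after gates, as in a datum.
\item[(A3)] It has exactly one limit cycle $\gamma$. Inside $\gamma$ there are a sink or source and three orbits going from this point to $\gamma$, which cut the interior of $\gamma$ into three regions. Each inner gate has one marker in each region.
\item[(A4)] For each $i\le36$ there is a closed orbit, separated from $\gamma$ by $\Gamma_1$, which separates two markers of the gate $b_i$ and also two markers of the gate $b_i'$.
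\end{itemize}
\end{defi}

These conditions are topological. As before, $D=d+4N$. The proof has four steps.

\emph{Step 1.} An admissible field of degree at most $D+1$ has, in some projective chart, a first integral built from the polynomial $F$ of a datum.

\emph{Step 2.} This first integral is close to the model, and yields a solution of $p=0$.

\emph{Step 3.} A solution of $p=0$ yields an admissible field of degree at most $D+1$.

\emph{Step 4.} Only finitely many portraits have to be tested.

\subsection{The first integral of an admissible field}

Let $X$ be admissible, of degree at most $D+1$, and apply Proposition~\ref{prop:darboux}. The pseudo-lines are straight, so the pins form an element of $S$. We pass to a projective chart $(x,y)$ in which they lie on the curve $F=0$ of a datum. In this chart, let $\ell_\infty=0$ be the original line at infinity, with $\ell_\infty$ affine and possibly constant.

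The curve $\widetilde F=0$ has more than $16N^2$ points in common with the irreducible curve $F=0$, so the two coincide. Thus $\theta=dH$, where
\begin{equation}\label{eq:H}
H=\Phi+w\log|F|,\qquad
\Phi=\sum_{i=1}^d\lambda_i\log|\ell_i|+\lambda_\infty\log|\ell_\infty|+\re(\alpha\log z).
\end{equation}
The numbers $\lambda_i,\lambda_\infty,w$ are positive. With $\Lambda=\sum_{i\le d}\lambda_i$ and $a=\re\alpha$, the residue theorem gives
\begin{equation}\label{eq:res}
\Lambda+\lambda_\infty+a+4Nw=0,\qquad\text{so}\quad |a|\ge\Lambda .
\end{equation}
Each $\Gamma_i$ contains $4N$ zeros of $F$. By (D3), we may write $\ell_i=y-u_i-v_ix$ with $|u_i|,|v_i|\le\delta^2$.

Near any point of the phase plane other than $p_0$, the function $e^H$ is a continuous first integral, constant on no open set. So $p_0$ is the sink or source of (A3).

The point $q_j$ of the datum is not on $\ell_\infty=0$, since a real branch of $F=0$ would then give an orbit outside $G$ tending to infinity. The half-branches at $q_j$ are alternately incoming and outgoing, so $q_j\ne p_0$. By \eqref{eq:H}, $q_j$ is a singular point outside $G$ with $2(j+2)$ sectors, all hyperbolic. Hence \emph{$q_j$ is the $j$-th marker of $X$}.

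The cycle $\gamma$ lies in $F=0$, since otherwise $\theta$ would be regular and exact near $\gamma$. It surrounds markers of inner gates. By (D3), the disc bounded by $\gamma$, and in particular $p_0=(x_0,y_0)$, lies in $\{x^2+y^2<100,\ y>\frac12\}$. By (D4), $\gamma$ does not meet the boundaries of the gates, so this disc contains the inner gates.

\subsection{From an admissible field to a solution}\label{sec:est}

In this subsection all implied constants depend only on $\nu$. In particular, they do not depend on $d$. The norm of a polynomial is the maximum modulus of its coefficients.

\smallskip
\emph{Normalization.} Scale $\ell_\infty$ and $|z|^2$ to have norm $1$, and put
\[
B=y\,\ell_\infty|z|^2,\qquad
\Omega=B\Big(\Lambda\frac{dy}{y}+\lambda_\infty\frac{d\ell_\infty}{\ell_\infty}+\re\big(\alpha\frac{dz}{z}\big)\Big).
\]
Then $\|B\|\asymp1$, $\Omega$ is polynomial of degree at most $3$, and $\Omega/B$ is closed. Scale $H$ so that $\|\Omega\|=1$. For $E=(x-x_0)\partial_x+(y-y_0)\partial_y$ we have
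\begin{equation}\label{eq:euler}
\Omega(E)=|z|^2\big[(\Lambda+\lambda_\infty+a)\,y\ell_\infty-\Lambda y_0\ell_\infty-\lambda_\infty\ell_\infty(p_0)\,y\big].
\end{equation}
So the bracket has norm $O(1)$. Its value at $p_0$ is $ay_0\ell_\infty(p_0)$, and its restriction to $y=0$ is $-\Lambda y_0\ell_\infty(x,0)$. Since $|a|\ge\Lambda$, $y_0>\frac12$ and $\|\ell_\infty\|=1$, we get $\Lambda=O(1)$. Therefore
\begin{equation}\label{eq:approx}
d\Phi=\Omega/B+O(\delta^2)\qquad\text{on }\{x^2+y^2\le100,\ |y|\ge\tfrac12\}.
\end{equation}

\smallskip
\emph{The residue $w$ is small.} Choose $i$ with $|B(b_i)|\asymp1$. Then $d\Phi=O(1)$ on the gate $b_i$. The closed orbit of (A4) meets the convex hull of the markers of this gate. It also meets the gate $b_i'$, so it reaches the boundary of the gate $b_i$. Since $H$ is constant along it, (D4) gives $w\log(1/R)=O(R)$. Using (D4) again, we obtain
\begin{equation}\label{eq:w}
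w=O(R),\qquad w\log|F|=O(R)\ \text{ on the boundaries of all gates.}
\end{equation}

\smallskip
\emph{The field is close to the model.} Let $i\le36$ be arbitrary. The closed orbit of (A4) meets the boundaries of the gates $b_i$ and $b_i'$ at points $u$ and $u'$. In the original plane, these points lie in a half-plane bounded by $\Gamma_1$ which does not contain $p_0$. The segment $[u,u']$ of the chart avoids $\Gamma_1$, so it is the segment joining them in that half-plane.

There $H$ is single-valued, and \eqref{eq:w} gives $\Phi(u)-\Phi(u')=O(R)$. By the mean value theorem, $d\Phi(u'-u)=O(R)$ at some point of the segment. We multiply by $B$ and use \eqref{eq:approx}, together with $|b_i'-b_i|=\delta^4$ and $R\le\delta^6$. For the unit vector $e=\delta^{-4}(b_i'-b_i)$ this gives
\[
\Omega(b_i)(e)=O(\delta^2).
\]
By (D2) the same holds for $\omega_\delta$. Thus $\Omega\wedge\omega_\delta$, of degree at most $5$, is $O(\delta^2)$ at all $b_i$, and hence in norm. By \eqref{eq:res}, \eqref{eq:euler} and \eqref{eq:w}, the part of degree $4$ of $\Omega(x\partial_x+y\partial_y)$ is $O(R)$.

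Consider the linear maps
\[
\mathcal M_\delta(\beta)=\big(\beta\wedge\omega_\delta,\ [\beta(x\partial_x+y\partial_y)]_4\big),\qquad
\mathcal L_\delta(C)=C\,d\omega_\delta-dC\wedge\omega_\delta ,
\]
defined on forms of degree at most $3$ and on polynomials of degree at most $4$, respectively. They annihilate $\omega_\delta$ and $B_0$, respectively.

The coefficients of $\omega_0$ are coprime, and the cubic part of $\omega_0(x\partial_x+y\partial_y)$ is $(\sqrt2-2)y(x^2+y^2)\neq0$. Hence $\ker\mathcal M_0=\R\omega_0$. If $\mathcal L_0(C)=0$, then $C/B_0$ is constant on the non-algebraic curves $|y|^{\sqrt2}=cr^2$. Hence $\ker\mathcal L_0=\R B_0$. For small $\delta$, both maps are therefore uniformly injective on fixed complements of these kernels.

We have shown $\mathcal M_\delta(\Omega)=O(\delta^2)$, so $\Omega=\kappa\omega_\delta+O(\delta^2)$ with $|\kappa|\asymp1$. As $\Omega/B$ is closed, it follows that $\mathcal L_\delta(B)=O(\delta^2)$. So $B=\kappa'B_0+O(\delta^2)$ with $|\kappa'|\asymp1$. By \eqref{eq:approx},
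\begin{equation}\label{eq:model}
d\Phi=\mu\,dH_\delta+O(\delta^2)\quad\text{on }\{\tfrac14\le r\le\tfrac34\},\qquad|\mu|\asymp1 .
\end{equation}
The period of $d\Phi$ along $r=\frac12$ is $T=2\pi\mu\delta+O(\delta^2)\neq0$. Hence this circle surrounds $p_0$, and by \eqref{eq:H} all periods of $d\Phi$ in the chart belong to $T\Z$.

\smallskip
\emph{The integers.} The convex hull of the markers of an inner gate meets all three regions of (A3). So it meets at least two of the three orbits. For each $j$, one orbit therefore meets both gates $g_0$ and $g_j$, and passes through boundary points $u_0,u_j$ of these gates.

By \eqref{eq:w}, the integral of $d\Phi$ along the orbit from $u_0$ to $u_j$ is $O(R)$. Its integral along the segment $[u_0,u_j]$ is then $k_jT+O(R)$ for some $k_j\in\Z$. On the other hand, along the line $y=2$,
\[
H_\delta(g_j)-H_\delta(g_0)=-2\log(1-2\delta t_j)=4\delta t_j+O(\delta^{7/4}).
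\]
Now \eqref{eq:model} gives $k_j=O(\delta^{-1/8})$ and $t_j=\frac\pi2k_j+O(\delta^{3/4})$. By (D1), $k_1=1$ and
\[
\xi_j=k_{j+1}-k_j+O(\delta^{5/8}).
\]
For small $\delta_0$ the error is less than $\delta^{1/2}$. The integers $k_{j+1}-k_j$ are then positive, and $|p|<1$ at this integer point. It is a solution of $p=0$.

\subsection{From a solution to an admissible field}\label{sec:constr}

Write a solution as $(k_{j+1}-k_j)_{1\le j\le\nu}$, with $k_0=0$ and $k_1=1$. Each choice below is made after the preceding ones have been fixed.

\smallskip
\emph{The gates.} Define $t_j$ by $-2\log(1-2\delta t_j)=2\pi\delta k_j$. In $y<0$, the function $H_0$ tends to $-\infty$ at the boundary and at infinity. It has a single critical point, which lies on $x=0$. So for small $\delta$ the leaf $C_i$ of $\omega_\delta$ through $b_i$ is closed. Take $b_i'\in C_i$ at distance $\delta^4$ from $b_i$. For small $\delta$ and $R$, conditions (D1) and (D2) hold.

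\smallskip
\emph{The curve.} Put $\chi=x(x-1)$, $O^-=(0,0)$ and $O^+=(1,0)$. For a point $q$ with ordinate $y_q\ne0$, consider the quartics
\[
Q_{q,\sigma}=\Big(\chi-\frac{\chi(q)}{y_q}\,y\Big)^2+(y^2-\sigma)\,|(x,y)-q|^2,\qquad
Q_{*,\sigma}=\chi^2+\kappa y^2(r^2-1)-\sigma,
\]
where $\kappa$ is a large constant. They have no real points at infinity.

The real zeros of $Q_{q,0}$ are the three nondegenerate minima $O^-,O^+,q$. Those of $Q_{*,0}$ are the nondegenerate minima $O^\pm$ and a smooth oval close to $r=1$, transversal to the rays from $o$. For small $\sigma>0$, the points $O^\pm$ are replaced by small ovals around them, while $q$ remains an isolated zero. Put
\[
F_0=Q_{*,\sigma_0}\prod_{j=1}^J\prod_{k=1}^MQ_{q_j,\sigma_{jk}},\qquad\deg F_0=4N .
\]

Begin with all $\sigma$'s equal to zero and all markers at the centers of their gates. At each center, $F_0$ has a definite leading form of degree $6M$. Fix $R$ so small that the inequalities in (D4) hold strictly for $F_0$.

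Now move the markers slightly, to distinct points lying on no $C_i$. In each of the gates $b_i,b_i'$, put two markers on opposite sides of $C_i$. Modulo $2\pi\delta$, the function $H_\delta$ has the same value $c$ at all $g_j$. In each inner gate, put the markers at the levels $c-2\varepsilon,c,c+2\varepsilon$, for a small $\varepsilon>0$. Surround the markers by small disjoint discs inside their gates, avoiding the $C_i$, on which $H_\delta$ varies by less than $\varepsilon/2$.

A real projective line other than $y=0$ misses one of $O^\pm$, and misses some marker $q$. So $Q_{q,0}$ has a non-real zero on it. By compactness of the space of lines, the condition on lines in (D3) holds for every polynomial of degree $4N$ close to $F_0$. The same is true of the condition on real zeros in (D3), and of the inequalities in (D4).

Next take the $\sigma$'s positive, small and rapidly decreasing. This creates $N$ small nested smooth ovals around each of $O^\pm$. Let $g$ be the product, over all $j$, of $j+2$ generic real lines through $q_j$. Then $\deg g\le4N$. Put
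\[
F=F_0+\eta g,\qquad\text{with $\eta>0$ small and generic.}
\]
Since $F_0$ vanishes to order $2M>j+2$ at $q_j$, the markers are ordinary multiple points as in (D4). The real zeros of $F$ form the two nests, an oval $\gamma$ near $r=1$, and small curves inside the discs around the markers. There are no other real singular points, since $-\eta$ is not a critical value of $F_0/g$.

The pencil spanned by $F_0$ and $g$ has no fixed component. It has a base point where the two curves are smooth and transversal: intersect a line of $g$ with the complex component of $F_0=0$ containing one of the smooth ovals. By Bertini's theorem, a pencil with reducible general member is composed with another pencil, and its general member is then singular at every base point. So $F$ is irreducible, and we have a datum.

\smallskip
\emph{The lines.} Call a finite family of lines \emph{good} if they cross pairwise in the strip $0<x<1$, and each of them meets $x=0$ and $x=1$ inside the innermost ovals.

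Let $P_*$ be a point of the strip where an oval of a nest meets $y=0$. Take a generic triangle $P_*UV$, a generic point $W$ of the line $P_*V$, generic lines $\Delta_0\ni W$ and $\Delta_1\ni U$, and one more generic line $\Delta_2$. Shrink this figure towards $P_*$, and then compress it vertically. The seven lines
\[
UV,\quad UP_*,\quad VP_*,\quad UW,\quad \Delta_0,\quad \Delta_1,\quad \Delta_2
\]
then form a good family.

Choose $K$ generic pins on the oval, very close to $P_*$. Lemma~\ref{lem:plan}(b) gives a realization of the plan whose lines, together with $\Delta_2$, form a good family. Finally, take $d_0$ lines in general position, with directions close to that of $\Delta_2$. Shrink their arrangement towards a generic point of $\Delta_2$ in the strip. These are the free lines.

We obtain a good family of $d$ lines $\ell_i=y-u_i-v_ix=0$. By B\'ezout's theorem they meet $F=0$ only on the nests, and transversally. Let $G$ be the union of these lines and the two nests.

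\smallskip
\emph{The field.} Take $w>0$ very small and generic $\lambda_i$ close to $\sqrt2/d$, and put
\[
H=\sum_{i=1}^d\lambda_i\log|\ell_i|+w\log|F|-\log r^2+\delta\vartheta,\qquad
\omega=r^2F\,\ell_1\cdots\ell_d\,dH .
\]
The field $X$ defined by $\omega$ has degree at most $D+1$. By Sard's theorem, the critical points of $H$ are nondegenerate for generic $\lambda_i$. So they are finitely many saddles and centers. The other singular points are the focus $o$, the vertices and the markers. The local first integral $e^H$ gives (G1) and (A2). Condition (G2) holds because the family is good, and (G5) by the choice of $d_0$. In the tiny bounded cells of the free lines, $H$ is strictly concave, which gives (G4).

We have $\sum\lambda_i+4Nw<2$, and every face lies in a half-plane. So $H\to-\infty$ along any path going to infinity in a face. No orbit outside $G$ can do this, which is the last condition of (A1).

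If a face does not contain $o$, then $H$ is single-valued in it and tends to $-\infty$ at its boundary, infinity included. The level curves near the boundary are closed. In the face containing $o$, extend the given transversal arc to a path ending at $o$, and cut along this path. A level curve starting near the edge stays near the boundary, meets no singular point, and does not go to infinity. So it returns to the arc. This proves (G3), and with it (A1).

Since the $\sigma$'s, the differences $\lambda_i-\sqrt2/d$ and $w$ are small, $H$ is $C^1$-close to $H_\delta$ near each $C_i$. Thus $C_i$ persists as a closed orbit, and (A4) holds.

Inside the small discs around the markers, replace $\log|F|$ by a smooth function, and call the resulting multivalued function $\widetilde H$. We have $\partial_rH_\delta<-1$ inside $\gamma$, and $\partial_r\log|F|\to-\infty$ at $\gamma$. For small $w$, therefore, $\widetilde H$ decreases from $+\infty$ to $-\infty$, with negative derivative, along each ray from $o$ to $\gamma$.

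Modulo $2\pi\delta$, the levels $c-\varepsilon,c+\varepsilon,c+3\varepsilon$ of $\widetilde H$ are three spirals from $o$ to $\gamma$. They avoid the small discs, so they are orbits of $X$, and they separate the markers as required. Near any closed orbit other than $\gamma$, the function $e^H$ is single-valued. So $\gamma$ is the only limit cycle, and (A3) holds.

\subsection{End of the proof}

Consider the field just constructed. Its number of singular points is bounded in terms of $D$, and each of them, except $o$, has at most $2D$ sectors. It has one limit cycle, and exactly $2d$ orbits tend to infinity. So it has a skeleton, containing the orbits named in (A3) and (A4), whose size is bounded by a computable function of $d_0+d_1+4N$.

List all finite portraits within this bound which display (A1)--(A4), and pair each with $n=D+1$. If $p=0$ has a solution, one of these pairs is realizable by Subsection~\ref{sec:constr}. If one of them is realizable, then $p=0$ has a solution by Subsection~\ref{sec:est}. \qed

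\section{Appendix}

\subsection{Corner maps}

\begin{lem}\label{lem:corner}
Let an analytic field have a topological saddle whose separatrices lie on two transversal lines $\ell=0$ and $\ell'=0$. Fix transversals across a separatrix $e$ in the first line and a separatrix $e'$ in the second. Let $\rho_e,\rho_{e'}$ be the distances to the lines at which an orbit crosses them.
\begin{itemize}
\item[(a)] If $\omega$ has linear part proportional to $a\ell'\,d\ell+a'\ell\,d\ell'$ with $aa'>0$, then $a\log\rho_e\sim a'\log\rho_{e'}$.
\item[(b)] If the field has a triple zero along $\ell=0$ and a simple zero along $\ell'=0$, then $-\log\rho_e\sim C\rho_{e'}^{-2}$. The constant $C>0$ depends on $e'$ and its transversal, but not on $e$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is the classical leading exponent of the Dulac map.

For (b), use the coordinates $u=\ell$, $v=\ell'$. After a change of time, $\dot u=u$ and $\dot v=vg(u,v)$, where $g(0,v)=-bv^2+O(v^3)$ with $b>0$. Multiplying $v$ by a positive function of $u$ equal to $1$ at $0$, we may assume that $g(u,0)=0$. Then $V=v^{-2}$ satisfies
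\[
\dot V=2b+O(V^{-1/2})+O(|u|V^{1/2}).
\]
The passage takes time $t=-\log\rho_e+O(1)$, and $\int|u|\,dt=O(1)$ along it. In a small neighborhood of the saddle we get first $V\asymp1+t$, and then $V\sim2bt$. Returning to the coordinate $\ell'$ and moving to the chosen transversal multiply $v$ asymptotically by a constant. This constant is the same on both sides of $e'$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:plan}}

The plan contains the points $U,V,P_k,P_k'$ and the lines $UV$, $\Delta_0$, $UP_k$, $VP_k$, $UP_k'$, with the conditions stated in (b). It also contains a line $\Delta$ avoiding $U$.

In a realization, send $UV$ to infinity. There are unique affine coordinates $(\mathsf x,\mathsf y)$ such that $\mathsf x$ is constant on the lines through $U$, $\mathsf y$ is constant on the lines through $V$, $\Delta_0=\{\mathsf x=\mathsf y\}$, $\mathsf x(P_1)=0$ and $\mathsf x(P_2)=1$. On $\Delta$, the function $\mathsf x$ is the projective coordinate equal to $\infty,0,1$ on $UV,UP_1,UP_2$. Its values on $UP_k$ and $UP_k'$ are the two coordinates of $P_k$.

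Since $S$ is projectively invariant, the condition $(P_k)\in S$ is a semialgebraic condition over $\mathbb Q$ on these $2K$ numbers. With auxiliary real unknowns, it becomes a system of equations of the forms
\[
x_i=1,\qquad x_i+x_j=x_k,\qquad x_ix_j=x_k .
\]
Represent each unknown by a point of $\Delta$ other than $\Delta\cap UV$. Add an auxiliary frame and, for each equation, von Staudt's ruler construction of a sum or a product (see \cite{Mn}). Each step joins two distinct points or intersects two distinct lines, and is valid for all real values of the unknowns. Also join each marked point of $\Delta$ to a point of the frame outside $\Delta$. This defines the plan and proves (a).

Under the assumptions of (b), these constructions give a realization. After a generic projective transformation fixing $\Delta$ pointwise, applied to the constructions only, no additional line passes through $U$. In affine coordinates centered at $U$, these lines are $\{\psi=1\}$ for linear forms $\psi$.

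Choose a linear form $\varphi$ whose kernel is close to $\Delta_1$. We may assume that the kernel contains no intersection point of an additional line with another additional line, or with a listed line through $U$. Apply to the additional points and lines the projective map
\[
\zeta\longmapsto \frac{\zeta}{1+t\varphi(\zeta)} .
\]
It preserves each line through $U$, so the result is again a realization with the same pins. It maps $\{\psi=1\}$ to $\{\psi+t\varphi=1\}$. As $t\to\infty$, the additional lines tend to $\ker\varphi$, and the intersection points tend to $U$. \qed

\end{document}
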